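\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}

\newcommand{\dd}{\textsf{Delete}}
\newcommand{\sv}{\textsf{Save}}
\newcommand{\ds}{\textsf{DeleteSave}}
\newcommand{\fold}{\textsf{Fold}}
\newcommand{\clone}{\textsf{Clone}}
\newcommand{\AT}{\textsf{AT}}
\newcommand{\chiDP}{\chi_{\textsf{DP}}}
\newcommand{\chiP}{\chi_{\textsf{P}}}

\begin{document}
\title{Weak degeneracy and the number of edges in\\ list-critical graphs and DP-critical graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Weak degeneracy records the colors that a greedy algorithm can save when a vertex has a longer list than one of its neighbors. We use such savings to count the edges of critical graphs. Kostochka and Yancey showed that the least average degree of large $k$-critical graphs tends to $k-\frac{2}{k-1}$, whereas the known lower bounds for list coloring and DP-coloring have the form $k-1+O(1/k)$. This paper closes the gap asymptotically in $k$. An $n$-vertex graph that is $k$-critical for the choice number, the paint number, the DP-chromatic number or the Alon--Tarsi number has at least $(k-O(k^{-1/2}))(n-1)/2$ edges, and this is best possible apart from the error term. We also show that the exact Kostochka--Yancey bound fails for DP-coloring for every odd $k\ge5$.
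\end{abstract}

\section{Introduction}

A greedy algorithm for list coloring can be analyzed by keeping track of list sizes alone. For a graph $G$, let $\mathbb{Z}^G$ denote the set of integer functions on $V(G)$. We think of $f\in\mathbb{Z}^G$ as giving the number of colors available at each vertex. If the vertices of a set $U$ are colored first, then a vertex $v\notin U$ keeps at least
\[
f_{-U}(v)=f(v)-|N_G(v)\cap U|
\]
colors. Restrictions of $f$ are again denoted by $f$, and $E[U]$ is the edge set of $G[U]$. Graphs are finite and simple unless they are called multigraphs.

\begin{definition}
An \emph{$f$-cover} of $G$ consists of a list $L(v)$ of exactly $f(v)$ colors for each vertex $v$, and a matching between $L(u)$ and $L(v)$ for each edge $uv$. We say $G$ is \emph{DP-$f$-colorable} if for every $f$-cover one can choose a color from each list so that no two chosen colors are matched. We say $G$ is \emph{$f$-AT} if the polynomial
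\[
P_G=\prod_{uv\in E(G),\ u<v}(x_u-x_v)
\]
has a monomial with nonzero coefficient in which each $x_v$ has exponent less than $f(v)$. Here $<$ is any linear order on $V(G)$. The pair $(G,f)$ is \emph{good} if $f$ is positive and $G$ is both DP-$f$-colorable and $f$-AT. The pair with no vertices is good.
\end{definition}

The \emph{DP-chromatic number} $\chiDP(G)$ \cite{DP} and the \emph{Alon--Tarsi number} $\AT(G)$ \cite{AT} are the least constants $f$ for which $G$ is DP-$f$-colorable and $f$-AT, respectively. The choice number $\chi_\ell$ and its online version, the paint number $\chiP$, satisfy $\chi\le\chi_\ell\le\chiDP$ and $\chi_\ell\le\chiP\le\AT$. We refer to \cite{Schauz} for the painting game and the last inequality.

\begin{definition}
The operation $\dd(u)$ replaces $(G,f)$ by $(G-u,f_{-\{u\}})$. It is \emph{legal} if $f(u)\ge1$. For an edge $uw$, the operation $\sv(u,w)$ removes this edge and lowers $f(u)$ by $f(w)$. It is \emph{legal} if $f(u)>f(w)\ge1$. The operation $\ds(u,w)$ is $\sv(u,w)$ followed by $\dd(u)$.
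\end{definition}

Thus $\ds(u,w)$ colors $u$ at no cost to $w$. It was introduced by Bernshteyn and Lee \cite{BL}, who call $G$ \emph{weakly $(f-1)$-degenerate} if legal $\dd$ and $\ds$ operations can remove all vertices from $(G,f)$. The separate operation $\sv$ comes from the work of Zhou, Zhu and Zhu \cite{ZZZ}. Han, Wang, Wu, Zhou and Zhu \cite{HWWZZ} studied planar graphs of girth five and locally planar graphs by arguing about pairs $(G,f)$ and handling each configuration with a sequence of $\dd$ and $\ds$ operations. Such an argument never looks at the colors, so it applies to several coloring parameters at once. We bring this method to a different question, the number of edges in critical graphs.

Let $\pi$ be one of the parameters above. A graph $G$ is \emph{$(\pi,k)$-critical} if $\pi(G)=k$ and $\pi(H)<k$ for every proper subgraph $H$. Such a graph has minimum degree at least $k-1$. For $k\ge4$, Gallai \cite{Gallai} proved that a $(\chi,k)$-critical graph other than $K_k$ has average degree at least $k-1+\frac{k-3}{k^2-3}$. Fifty years later, Kostochka and Yancey \cite{KY} proved that every $(\chi,k)$-critical graph $G$ with $n$ vertices satisfies
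\begin{equation}\label{eq:KY}
2|E(G)|\ge\Bigl(k-\frac{2}{k-1}\Bigr)(n-1)+2,
\end{equation}
which is sharp for infinitely many $n$.

The proof of \eqref{eq:KY} contracts color classes and permutes colors, and the corresponding problem for lists has remained open. Gallai's bound for list-critical graphs was improved by Kostochka and Stiebitz \cite{KS}, by Kierstead and Rabern \cite{KR}, and by Cranston and Rabern \cite{CR}. The last two papers also treat $\chiP$ and $\AT$. Bernshteyn and Lee \cite{BL} proved a bound of Gallai's type for weak degeneracy. For large $k$, the strongest result known to us is that of Bradshaw, Choi, Kostochka and Xu \cite{BCKX}: for $k\ge5$, a $(\chiDP,k)$-critical or $(\chi_\ell,k)$-critical graph with at least $k+2$ vertices has average degree at least
\[
k-1+\Bigl\lceil\frac{k^2-7}{2k-7}\Bigr\rceil^{-1}.
\]
All of these bounds exceed the trivial bound $k-1$ by $O(1/k)$, while \eqref{eq:KY} exceeds it by almost $1$ for large $n$.

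This paper proves that the true excess is $1-o(1)$ for all four parameters. Because of \eqref{eq:KY}, it is enough to consider $(k-1)$-colorable graphs. For the induction we need a statement that allows shorter lists.

\begin{theorem}\label{thm:main}
Let $q\ge500^2$ be an integer, let $G$ be a graph with $\chi(G)\le q$, and let $f\in\mathbb{Z}^G$ satisfy $f\le q$. Assume that every nonempty set $A\subseteq V(G)$ satisfies
\[
2|E[A]|+2\sum_{v\in A}(q-f(v))<\Bigl(q+1-\frac{500}{\sqrt q}\Bigr)|A|+50\sqrt q .
\]
Then $(G,f)$ is good.
\end{theorem}

The constant function $f=q$ gives the following corollary. (For $q<500^2$ the graph in question is $(q-1)$-degenerate.)

\begin{corollary}
If $G$ is $q$-colorable and its maximum average degree is at most $q+1-500/\sqrt q$, then $\chi_\ell(G)$, $\chiP(G)$, $\chiDP(G)$ and $\AT(G)$ are all at most $q$.
\end{corollary}

Several ingredients of the proof of Theorem~\ref{thm:main} come from earlier work. The potential function, the clusters, and the idea of replacing a vertex by a twin of its neighbor are due to Kostochka and Yancey \cite{KY}. Potentials that depend on list sizes are used in \cite{BCKX}. Bounds on the number of edges between vertices of low and high degree appear in \cite{KS,KY,KR}, and random choices are used to organize savings in \cite{BL}. Two things take the place of the contraction argument of \cite{KY}. A fixed ordinary $q$-coloring tells us which vertices may be replaced by twins, and the term $50\sqrt q$ pays for the edges that a replacement creates. The configurations in which a replacement would cost more are shown to be rare by means of $\sv$ and $\ds$.

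Our main result is deduced from Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:crit}
Let $k\ge4$ and $\pi\in\{\chi_\ell,\chiP,\chiDP,\AT\}$. Every $(\pi,k)$-critical graph $G$ with $n$ vertices satisfies
\[
2|E(G)|\ge\Bigl(k-\frac{500}{\sqrt{k-1}}\Bigr)(n-1).
\]
\end{theorem}

Let $a_\pi(k)$ be the limit inferior of the average degrees of $(\pi,k)$-critical graphs as the number of vertices grows. Theorem~\ref{thm:crit} and a standard example, recalled in Section~\ref{sec:crit}, give
\[
k-\frac{500}{\sqrt{k-1}}\le a_\pi(k)\le k-\frac2{k-1}.
\]
So $a_\pi(k)=k-o(1)$. The result is asymptotic: the constant is not optimized, and the bound overtakes the earlier ones only when $k$ is a little larger than $500^2$. We do not decide whether \eqref{eq:KY} itself holds for list-critical graphs. For DP-critical graphs it does not, since Proposition~\ref{prop:DP} shows that $a_{\chiDP}(k)<k-\frac2{k-1}$ for every odd $k\ge5$.

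\section{Some preliminaries}

For positive $f$, let $I_f$ be the ideal generated by the powers $x_v^{f(v)}$ in the ring of rational polynomials. Then $G$ is $f$-AT if and only if $P_G\notin I_f$. We write $\Delta(z_1,\dots,z_t)$ for the Vandermonde determinant. A vertex is \emph{complete} to a set if it is adjacent to every vertex of that set.

\begin{observation}\label{obs:split}
If $(G[U],f)$ and $(G-U,f_{-U})$ are good, then $(G,f)$ is good. The same holds for DP-colorability alone, and for the AT property alone.
\end{observation}

Indeed, a cover can be colored first on $U$ and then on $G-U$. The terms of $P_G$ whose total degree in the variables of $U$ is $|E[U]|$ add up to
\[
\pm P_{G[U]}\,P_{G-U}\prod_{v\notin U}x_v^{|N_G(v)\cap U|},
\]
and this polynomial has a monomial of the required kind.

An operation on pairs is \emph{safe} if its input is good whenever its output is good. By Observation~\ref{obs:split}, a legal $\dd$ operation is safe. It is also safe to \emph{discard} a vertex $v$ with $\deg(v)<f(v)$, that is, to remove $v$ without changing any other value of $f$. If $G$ is connected, $f\ge\deg$, and $f(v)>\deg(v)$ for some $v$, then all vertices can be discarded one after another, beginning with $v$.

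\begin{proposition}\label{prop:save}
A legal operation $\sv(u,w)$ is safe. Hence so is a legal operation $\ds(u,w)$.
\end{proposition}

\begin{proof}
Assume the output is good. Given an $f$-cover, remove $f(w)$ colors from $L(u)$, including all those matched to $L(w)$. The edge $uw$ then imposes no constraint, so a coloring exists.

Also $x_u^{f(w)}P_{G-uw}\notin I_f$, and therefore $(x_u^{f(w)}-x_w^{f(w)})P_{G-uw}\notin I_f$. The latter polynomial is a multiple of $P_G$, so $P_G\notin I_f$.
\end{proof}

Bernshteyn and Lee \cite{BL} proved that a connected graph is weakly $(\deg-1)$-degenerate unless each of its blocks is a complete graph or a cycle. We use their theorem in the following form.

\begin{proposition}\label{prop:GDP}
If $G$ is connected and $(G,\deg_G)$ is not good, then every block of $G$ is a complete graph or a cycle.
\end{proposition}

We need two more operations. In the first, two non-adjacent vertices together save a color for a common neighbor.

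\begin{proposition}\label{prop:fold}
Let $T$ be a clique of $t\ge1$ vertices, and let $y,y'$ be two vertices outside $T$. Assume that $N(y)=T$ and $1\le f(y)\le t+1$, and that every $z\in T$ has $N[z]=T\cup\{y,y'\}$ and $f(z)=t+1$. Let $\fold(T,y)$ be the operation that removes $T\cup\{y\}$ and lowers $f(y')$ by $t+1-f(y)$. This operation is safe.
\end{proposition}

\begin{proof}
Assume the output is good. Take an $f$-cover and fix $z\in T$. Call a color of $y'$ \emph{acceptable} if $y$ has a color such that the two together are matched to at most one color of $z$. If some color of $y$ is not matched to $L(z)$, then every color of $y'$ is acceptable. Otherwise $L(y)$ is matched to $f(y)$ colors of $z$, and an unacceptable color must be matched to one of the other $t+1-f(y)$ colors of $z$. Hence $G-T$ has a coloring that leaves at least $t$ colors at $z$. Every other vertex of $T$ has at least $t-1$ colors left, so $T$ can be colored greedily with $z$ last.

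Let $z_1,\dots,z_t$ be the variables of $T$. Then
\[
P_G=\pm P_{G-T-y}\cdot\frac{\Delta(z_1,\dots,z_t,x_y,x_{y'})}{x_y-x_{y'}} .
\]
The coefficient of $z_1z_2^2\cdots z_t^t$ in the fraction is $\pm(x_y^{t+1}-x_{y'}^{t+1})/(x_y-x_{y'})$. So the coefficient of $z_1z_2^2\cdots z_t^t\,x_y^{f(y)-1}$ in $P_G$ is $\pm x_{y'}^{t+1-f(y)}P_{G-T-y}$, which shows that $G$ is $f$-AT.
\end{proof}

Two vertices $u,v$ are \emph{twins} in $(G,f)$ if $N[u]=N[v]$ and $f(u)=f(v)$. If $T$ is a nonempty set of pairwise twins, then $N[T]$ denotes their common closed neighborhood, and $N(T)=N[T]\setminus T$. The second operation is a version of a reduction from \cite{KY} that depends only on list sizes.

\begin{proposition}\label{prop:clone}
Let $T$ be a set of $t\ge1$ pairwise twins with $f(z)=\deg(z)$ for $z\in T$, and let $w\in N(T)$ satisfy $\deg(w)-t<f(w)$. Let $\clone(T,w)$ be the operation that replaces the edges at $w$ by edges from $w$ to all vertices of $N[T]\setminus\{w\}$, and gives $w$ the value of $f$ on $T$. This operation is safe.
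\end{proposition}

\begin{proof}
Assume the output $(G',f')$ is good, and put $S=N(T)\setminus\{w\}$. Take an $f$-cover of $G$ and fix $z\in T$. Form a cover of $G'$ as follows. Keep the given cover on $G-T-w$. Give each vertex of $T\cup\{w\}$ a copy of $L(z)$ and copies of the matchings between $z$ and $S$, and use identity matchings inside $T\cup\{w\}$. A coloring of this cover yields a coloring of $G-T-w$ that leaves at least $t+1$ colors at $z$. Return to $G$ and color $w$, which has fewer than $f(w)$ colored neighbors. Now $z$ has at least $t$ colors left and every other vertex of $T$ has at least $t-1$. So the coloring extends to $T$.

For the AT property, let $z_1,\dots,z_t$ be the variables of $T$. Use the variable $x_w$ for $w$ in $G$, and a new variable $z_0$ for $w$ in $G'$. Let $I$ be the ideal generated by $I_f$ and $z_0^{f'(w)}$. It is invariant under permutations of $z_0,\dots,z_t$. Put
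\[
Q=P_{G-T-w},\qquad g(x)=\prod_{u\in S}(x-x_u),\qquad p=\prod_{u\in N_G(w)\setminus T}(x_w-x_u).
\]
Then
\[
P_G=\pm\, p\,Q\,\Delta(z_1,\dots,z_t,x_w)\prod_{j=1}^tg(z_j),\qquad
P_{G'}=\pm\, Q\,\Delta(z_0,\dots,z_t)\prod_{j=0}^tg(z_j).
\]
Let $\Delta_i$ be the Vandermonde determinant of $z_0,\dots,z_t,x_w$ with $z_i$ omitted. Expanding a determinant with two rows of ones shows that $\Delta(z_0,\dots,z_t)=\sum_{i=0}^t\pm\Delta_i$.

Suppose $P_G\in I$. By symmetry, $p\,Q\,\Delta_i\prod_{j\ne i}g(z_j)\in I$ for each $i$. Multiplying by $\pm g(z_i)$ and adding, we obtain $pP_{G'}\in I$. But $p$ is monic in $x_w$ of degree less than $f(w)$, and $P_{G'}$ does not involve $x_w$. Taking the leading coefficient in $x_w$ gives $P_{G'}\in I_{f'}$, a contradiction.
\end{proof}

Finally, we use the Lov\'asz Local Lemma \cite{AS}: if each of finitely many events has probability at most $p$ and is mutually independent of all but at most $d$ of the others, and $\mathrm{e}\,p(d+1)\le1$, then with positive probability none of them occurs.

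\section{Proof of Theorem~\ref{thm:main}}

Fix $q$, and put
\[
r=\sqrt q\ge500,\qquad \varepsilon=500/r\le1,\qquad J=20r\le q/25 .
\]
For a pair $(G,f)$ and $A\subseteq V(G)$, let
\[
c_{G,f}(A)=2|E[A]|+2\sum_{v\in A}(q-f(v))-(q+1-\varepsilon)|A| .
\]
The inequality in Theorem~\ref{thm:main} says that $c_{G,f}(A)<50r$ for nonempty $A$. Applied to single vertices, it shows that $f$ is positive. For disjoint sets $A$ and $B$ we have
\begin{equation}\label{eq:add}
c_{G,f}(A\cup B)=c_{G,f}(A)+c_{G-A,f_{-A}}(B).
\end{equation}

Suppose the theorem fails. Choose a counterexample $(G,f)$ that, in this order of priority,
\begin{enumerate}[label=(\roman*),nosep]
\item minimizes $|V(G)|$,
\item minimizes $c_{G,f}(V(G))$,
\item maximizes $\sum_v f(v)$,
\item maximizes the number of pairs of twins.
\end{enumerate}
Write $V=V(G)$, $n=|V|$ and $c=c_{G,f}$, and fix a proper $q$-coloring $\psi$ of $G$. For $v\in V$ let
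\[
h(v)=\deg_G(v)-f(v),\qquad s(v)=h(v)+q-f(v).
\]
For $A\subseteq V$, we write $h(A)$ and $s(A)$ for the sums of these functions over $A$. Then
\begin{equation}\label{eq:cV}
c(V)=s(V)-n+\varepsilon n .
\end{equation}
The \emph{residual pair} of $A$ is $(G[A],f_{-(V\setminus A)})$. In this pair a vertex $v$ has value $\deg_{G[A]}(v)-h(v)$.

\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}[label=\textup{(\arabic*)},nosep]
\item No nonempty set has a good residual pair. In particular, $h(v)\ge0$ for all $v\in V$.
\item $c(A)<0$ for every nonempty proper subset $A$ of $V$.
\item $h(V)\le s(V)<n-450n/r$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (i), every proper induced subgraph of $G$ forms a good pair with $f$. So (1) follows from Observation~\ref{obs:split}.

Let $A$ be a nonempty proper subset of $V$. By (1), the pair $(G-A,f_{-A})$ is not good. By (i), some nonempty $B\subseteq V\setminus A$ has $c_{G-A,f_{-A}}(B)\ge50r$. Since $c(A\cup B)<50r$, statement (2) follows from \eqref{eq:add}.

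If $n\le q$, then $s(v)\ge q-\deg_G(v)\ge q-n+1$ for every $v$. Then \eqref{eq:cV} gives $c(V)\ge n(q-n)+\varepsilon n\ge\varepsilon q=500r$, which is false. So $n>q$ and $c(V)<50r<50n/r$. Now (3) follows from \eqref{eq:cV}.
\end{proof}

A vertex $v$ is \emph{poor} if $s(v)=0$, that is, if $\deg_G(v)=f(v)=q$. It is \emph{rich} if $h(v)>r/5$. Every vertex that is not poor contributes at least $1$ to $s(V)$. We shall contradict Lemma~\ref{lem:basic}(3) by showing that the other vertices make up for almost all of the poor ones. We begin with the neighbors of a clique of poor vertices.

\begin{lemma}\label{lem:partial}
Let $K$ be a clique of poor vertices. If $y\notin K$ is not complete to $K$, then $y$ has at most $h(y)+1$ neighbors in $K$.
\end{lemma}

\begin{proof}
Suppose not, and choose a neighbor $z$ and a non-neighbor $z'$ of $y$ in $K$. In the residual pair of $K\cup\{y\}$, the vertices $z$ and $z'$ have values $|K|$ and $|K|-1$, and $y$ has value at least $2$. So we may apply $\ds(z,z')$ and then $\dd(y)$. In the remaining clique each value is at least the degree, with strict inequality at $z'$. Thus the residual pair is good, contrary to Lemma~\ref{lem:basic}(1).
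\end{proof}

\begin{lemma}\label{lem:tree}
Let $Y$ be a nonempty independent set, and let $\mathcal{F}$ be a family of disjoint cliques of poor vertices in $G-Y$, with no edges between different cliques. Assume that each $T\in\mathcal{F}$ has exactly two neighbors in $Y$, both complete to $T$. If these pairs of neighbors, one for each $T$, are the edges of a tree $\Gamma$ on $Y$, then
\[
h(Y)\ge\sum_{T\in\mathcal{F}}(|T|-1).
\]
\end{lemma}

\begin{proof}
Identify the edges of $\Gamma$ with the members of $\mathcal F$. For a subtree $\Gamma'$, let
\[
\mu(\Gamma')=h(V(\Gamma'))-\sum_{T\in E(\Gamma')}(|T|-1).
\]
Suppose $\mu(\Gamma)\le-1$. By passing to a subtree, we may assume that $\mu\ge0$ on all proper subtrees. Choose a root, and let $\Gamma_y$ be the subtree formed by $y$ and its descendants.

Start from the residual pair of $Y\cup\bigcup\mathcal F$, in which each vertex of a clique $T\in\mathcal F$ has value $|T|+1$. We remove the non-root vertices of $\Gamma$, children before parents. We claim that once the children of $y$ have been removed, the degree of $y$ minus its value equals $\mu(\Gamma_y)$. This is true if $y$ has no children. Assume it is true for a non-root vertex $y$, and let $T$ be the clique that joins $y$ to its parent $y'$. Since
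\[
\mu(\Gamma_y)+\mu(\Gamma-V(\Gamma_y))-(|T|-1)=\mu(\Gamma)\le-1,
\]
we have $0\le\mu(\Gamma_y)\le|T|-2$. The value of $y$ is $|T|-\mu(\Gamma_y)$, so $\fold(T,y)$ applies. It lowers the degree of $y'$ by $|T|$ and the value of $y'$ by $\mu(\Gamma_y)+1$. Their difference thus changes by $\mu(\Gamma_y)-(|T|-1)$, and the claim follows by induction.

At the end only the root is left, with value $-\mu(\Gamma)\ge1$. This contradicts Lemma~\ref{lem:basic}(1).
\end{proof}

A \emph{cluster} is a set consisting of a poor vertex and all its twins. The clusters partition the poor vertices. If $T$ is a cluster, then $|N[T]|=q+1$, so two vertices of $N[T]$ have the same color under $\psi$. Fix two such vertices and call them the \emph{partners} of $T$. They are non-adjacent, and hence they lie in $N(T)$.

\begin{lemma}\label{lem:clone}
Let $T$ be a cluster. Assume that $w\in N(T)$ is not a partner of $T$ and that $|N[T]\setminus N[w]|\le J$. Then either $h(w)\ge|T|$, or $w$ belongs to a cluster larger than $T$.
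\end{lemma}

\begin{proof}
Assume $h(w)<|T|$, and let $(G',f')$ be obtained by $\clone(T,w)$. By Proposition~\ref{prop:clone}, this pair is not good. In $G'$, the vertex $w$ has $q$ neighbors, and two of them have the same color under $\psi$. So $w$ can be recolored, and $\chi(G')\le q$.

The operation creates at most $J$ new edges and lowers no value of $f$. By Lemma~\ref{lem:basic}(2), every nonempty proper subset $A$ of $V$ satisfies
\[
c_{G',f'}(A)\le c(A)+2J<50r .
\]
The number of edges changes by $q-\deg_G(w)$ and the value of $w$ rises by $q-f(w)$. Hence
\[
c_{G',f'}(V)=c(V)-2h(w)<50r .
\]
So $(G',f')$ is also a counterexample. By (ii) and (iii), we have $h(w)=0$ and $f(w)=q$. Thus $w$ is poor, and it lies in a cluster $T'$.

Every pair of twins of $(G,f)$ that avoids $w$ is a pair of twins of $(G',f')$, because $N[T]$ contains both of its vertices or neither. The vertex $w$ has $|T'|-1$ twins in $(G,f)$ and at least $|T|$ twins in $(G',f')$. By (iv), $|T'|>|T|$.
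\end{proof}

Let $X$ be the set of poor vertices. By Lemma~\ref{lem:basic}(1) and Proposition~\ref{prop:GDP}, every block of $G[X]$ is a complete graph or a cycle. We partition $X$ into cliques, called \emph{parts}, as follows. In each component of $G[X]$ choose a root, which is a part by itself. For each block $B$ that has an edge, let $v_B$ be its vertex nearest to the root. If $B$ is complete, then $V(B)\setminus\{v_B\}$ is a part. Otherwise each vertex of $B-v_B$ is a part by itself.

List the parts block by block, moving away from the roots. Each part has edges to at most two earlier parts. So the parts can be divided into three \emph{classes}, with no edge between two parts of the same class.

For a part $K$, let $K^+$ consist of $K$ and all non-rich vertices that are complete to $K$. We say $K$ is
\begin{itemize}[nosep]
\item \emph{small} if $|K|<r$,
\item \emph{loose} if $|K|\ge r$ and $|K^+|<q+1-J$,
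\item \emph{tight} if $|K|\ge r$ and $|K^+|\ge q+1-J$.
\end{itemize}
Let $X_1$, $X_2$ and $X_3$ be the unions of the small, loose and tight parts, respectively.

\begin{lemma}\label{lem:small}
Every independent set $Z$ of poor vertices satisfies $|Z|\le112n/q$. Consequently, $|X_1|\le336n/r$.
\end{lemma}

\begin{proof}
Let $A$ and $B$ be disjoint subsets of $V\setminus Z$. Define a bipartite multigraph $M$ on $A\cup B$ as follows. Each $z\in Z$ that has exactly one neighbor in $A$ and exactly one neighbor in $B$ is an edge of $M$ joining these two neighbors. We claim that
\begin{equation}\label{eq:M}
|E(M)|\le\sum_{v\in A\cup B}(3h(v)+4).
\end{equation}

Suppose not. By repeatedly removing a vertex $v$ of degree at most $3h(v)+4$, we reach a nonempty submultigraph $M'$ whose degrees satisfy $D(v)\ge3h(v)+5$. Split each vertex $v$ of $M'$ into $\lfloor D(v)/3\rfloor$ vertices of degree $3$ and at most one vertex of smaller degree. By K\"onig's theorem, the resulting multigraph has a proper $3$-edge-coloring. One color class gives a set $F\subseteq E(M')$ with
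\[
\lfloor D(v)/3\rfloor\le\deg_F(v)\le\lceil D(v)/3\rceil\qquad\text{for all }v\in V(M').
\]
In particular, $\deg_F(v)>h(v)$ and $D(v)-2\deg_F(v)\ge(D(v)-4)/3>h(v)$.

Consider the residual pair of $V(M')\cup E(M')$, regarded as a subset of $V$. Each $z\in E(M')$ has degree $2$ and value $2$. For each $z\in F$, apply $\sv(a,z)$, where $a$ is the neighbor of $z$ in $A$. These operations are legal, because the value of $a$ stays at least $D(a)-h(a)-2\deg_F(a)\ge1$.

Now discard the vertices of $F$, which have degree $1$. Each $b\in B\cap V(M')$ has then lost more than $h(b)$ neighbors, so it can be discarded. The remaining vertices of $E(M')$ now have degree $1$, and we discard them. Finally, each $a\in A\cap V(M')$ has lost $D(a)>h(a)+2\deg_F(a)$ neighbors, so it can be discarded as well. This contradicts Lemma~\ref{lem:basic}(1) and proves \eqref{eq:M}.

Put each vertex of $V\setminus Z$ independently into $A$ with probability $1/q$, into $B$ with probability $1/q$, and into neither set otherwise. A vertex of $Z$ becomes an edge of $M$ with probability
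\[
\frac{q(q-1)}{q^2}\Bigl(1-\frac2q\Bigr)^{q-2}\ge\Bigl(1-\frac1q\Bigr)\mathrm{e}^{-2}>\frac18 .
\]
Taking expectations in \eqref{eq:M} and using $h(V)<n$, we get $|Z|/8\le14n/q$.

One vertex from each part in a given class forms an independent set. So there are at most $336n/q$ parts, and $|X_1|\le336nr/q=336n/r$.
\end{proof}

\begin{lemma}\label{lem:loose}
We have
\[
\frac J2\,|X_2|\le102n+\sum_{v\text{ rich}}\deg_G(v).
\]
\end{lemma}

\begin{proof}
We say a vertex $y$ \emph{splits} a part $K$ if $y\notin K$, $y$ is not rich, and $y$ has both a neighbor and a non-neighbor in $K$. A vertex of a loose part $K$ has more than $J$ neighbors outside $K^+$, and each of these is rich or splits $K$.

Fix one of the three classes. Let $\mathcal K$ be the family of its loose parts, and let $Y$ be the set of vertices that split a member of $\mathcal K$. There are no edges between members of $\mathcal K$, so $Y$ is disjoint from $\bigcup\mathcal K$. For $y\in Y$, let $D(y)$ be the number of edges from $y$ to those members of $\mathcal K$ that it splits. Apply the following steps as long as possible, updating $D$ after each step.
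\begin{itemize}[nosep]
\item If $y\in Y$ has $D(y)\le2h(y)+32$, then mark the edges counted by $D(y)$ and remove $y$ from $Y$.
\item If fewer than half of the vertices of some $K\in\mathcal K$ have a neighbor in $Y$ that splits $K$, then remove $K$ from $\mathcal K$.
\end{itemize}
At most $2h(V)+32n\le34n$ edges are marked. When $K$ is removed, more than half of its vertices have had all their edges to vertices splitting $K$ marked. So at least $J|K|/2$ edges leaving $K$ are marked or end at a rich vertex. If $\mathcal K$ becomes empty for each of the three classes, then the lemma follows by adding these estimates.

Suppose instead that the process stops with $\mathcal K\ne\emptyset$. We show that the residual pair of the final set $Y\cup\bigcup\mathcal K$ is good. Write $Y=\{y_1,\dots,y_m\}$, and for $z\in\bigcup\mathcal K$ let
\[
d_i(z)=|N_G(z)\cap\{y_i,\dots,y_m\}|.
\]
Call a vertex $z$ of $K\in\mathcal K$ \emph{eligible} if $d_i(z)>d_i(z')$ for some $i$ and some $z'\in K$.

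Each $K\in\mathcal K$ has at least $r/2$ eligible vertices. Indeed, the non-eligible vertices of $K$ agree on every $d_i$, so they all have the same neighbors in $Y$. If one of these neighbors splits $K$, then Lemma~\ref{lem:partial} shows that at most $r/5+1$ vertices of $K$ are non-eligible. Otherwise every vertex of $K$ with a neighbor in $Y$ that splits $K$ is eligible, and there are at least $|K|/2$ such vertices. As $|K|\ge r$, the assertion holds in both cases.

Independently for each $K\in\mathcal K$, choose an eligible vertex $z_K$ uniformly at random. For $y\in Y$, let $\mathcal E_y$ be the event that at most $h(y)$ of the neighbors counted by $D(y)$ are not chosen. Since $D(y)>2h(y)+32$, this event implies that at least half of these neighbors are chosen. Any $j$ given vertices are all chosen with probability at most $(2/r)^j$. Therefore
\[
\Pr(\mathcal E_y)\le2^{D(y)}(2/r)^{D(y)/2}=(8/r)^{D(y)/2}\le r^{-D(y)/4}\le q^{-4}.
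\]
The event $\mathcal E_y$ is determined by the choices in at most $\deg_G(y)\le2q$ parts, and each part has at most $q^2$ neighbors. So $\mathcal E_y$ is mutually independent of all but at most $2q^3$ other events. By the Local Lemma, we can fix the vertices $z_K$ so that no event $\mathcal E_y$ occurs.

For each $K$, fix an index $i_K$ and a vertex $z'_K\in K$ with $d_{i_K}(z_K)>d_{i_K}(z'_K)$. For $i=1,\dots,m$ in turn, apply $\ds(z_K,z'_K)$ for every $K$ with $i_K=i$, and then apply $\dd(y_i)$. Just before $z_K$ is removed, each $z\in K$ has value $|K|-1+d_{i_K}(z)$. So the operation $\ds(z_K,z'_K)$ is legal. Just before $y_i$ is removed, it still has more than $h(y_i)$ neighbors, because $\mathcal E_{y_i}$ does not occur. So its value is positive.

What is left is the disjoint union of the cliques $K\setminus\{z_K\}$. Each value is at least the degree, with strict inequality at every $z'_K$. Hence the residual pair is good, contrary to Lemma~\ref{lem:basic}(1).
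\end{proof}

It remains to deal with the tight parts. A cluster is \emph{big} if it has at least $q-J$ vertices. Let $b$ be the number of big clusters, and let $W$ be the set of all their partners. Then
\begin{equation}\label{eq:b}
b\le\frac{n}{q-J}\le\frac{25n}{24q}\qquad\text{and}\qquad|W|\le2b .
\end{equation}

\begin{lemma}\label{lem:tight}
Every vertex of $X_3$ lies in a big cluster or in $W$. Consequently, $|X_3\cup W|\le b(q+1)$.
\end{lemma}

\begin{proof}
Let $K$ be a tight part. If $y,y'\in K^+\setminus K$ were non-adjacent, then Lemma~\ref{lem:tree}, applied to a tree with one edge, would give $2r/5\ge h(y)+h(y')\ge|K|-1\ge r-1$. So $K^+$ is a clique.

Let $T$ be a largest cluster that meets $K^+$. Each vertex of $T$ is non-rich and has $K$ in its closed neighborhood. Hence $T\subseteq K^+\subseteq N[T]$. The clique $K^+$ contains at most one partner of $T$. Let $w$ be any other vertex of $K^+\setminus T$. Then $|N[T]\setminus N[w]|\le q+1-|K^+|\le J$. By Lemma~\ref{lem:clone} and the choice of $T$, we have $h(w)\ge|T|$.

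In particular, no such $w$ lies in $K$, so $|T|\ge|K|-1\ge r-1$. Every such $w$ is therefore rich, which is impossible in $K^+$. It follows that $K^+$ consists of $T$ and at most one partner of $T$. Thus $|T|\ge q-J$, and the first statement holds. The second follows because a cluster $T$ and its partners lie in $N[T]$.
\end{proof}

\begin{lemma}\label{lem:pay}
We have $h(W)\ge b(q-3J)$.
\end{lemma}

\begin{proof}
If an edge joins two clusters, then all possible edges join them. For two big clusters this would give a poor vertex of degree at least $2(q-J)-1>q$. So there are no edges between big clusters, and hence no vertex of $W$ lies in a big cluster.

Let $\Gamma$ be the multigraph on $W$ in which each big cluster is an edge joining its two partners. Consider a component of $\Gamma$ with vertex set $W_0$ and $b_0\ge1$ edges. It suffices to show that $h(W_0)\ge b_0(q-3J)$. The coloring $\psi$ is constant on $W_0$, so $W_0$ is independent in $G$. Each of the $b_0$ clusters sends at least $2(q-J)$ edges to $W_0$, and
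\[
h(W_0)\ge\sum_{y\in W_0}\deg_G(y)-q|W_0| .
\]
If $|W_0|\le b_0$, then $h(W_0)\ge b_0(q-2J)$.

Otherwise the component is a tree and $|W_0|=b_0+1$. If one of its clusters has a third neighbor in $W_0$, then
\[
h(W_0)\ge(2b_0+1)(q-J)-q(b_0+1)\ge b_0(q-3J).
\]
If not, then Lemma~\ref{lem:tree} gives $h(W_0)\ge b_0(q-J-1)$.
\end{proof}

We can now count the vertices of $G$. Let $R$ be the set of rich vertices outside $W$, and let $U=V\setminus(X\cup W\cup R)$. The sets $U$, $R$ and $W$ are disjoint, and no vertex of $U$ is poor. Hence
\begin{equation}\label{eq:s}
s(V)\ge|U|+h(R)+h(W).
\end{equation}
Each $v\in R$ has $h(v)>r/5\ge100$, and so
\[
\frac2J\deg_G(v)\le\frac{q+h(v)}{10r}=\frac r{10}+\frac{h(v)}{10r}\le h(v)-1 .
\]
By \eqref{eq:b}, the degrees of the vertices in $W$ add up to at most $2bq+h(V)\le4n$. Lemma~\ref{lem:loose} therefore gives
\[
|X_2|\le h(R)-|R|+\frac{106n}{10r}\le h(R)-|R|+\frac{11n}r .
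\]
By Lemmas~\ref{lem:tight} and~\ref{lem:pay} and by \eqref{eq:b},
\[
|X_3\cup W|\le h(W)+b(3J+1)\le h(W)+\frac{63n}r .
\]
Combining these estimates with Lemma~\ref{lem:small} and \eqref{eq:s}, we obtain
\[
n\le|U|+|R|+|X_1|+|X_2|+|X_3\cup W|\le s(V)+\frac{(336+11+63)n}{r}=s(V)+\frac{410n}r .
\]
This contradicts Lemma~\ref{lem:basic}(3), and Theorem~\ref{thm:main} is proved. \qed

\section{Proof of Theorem~\ref{thm:crit}}\label{sec:crit}

Applied directly to a $(k-1)$-colorable critical graph, Theorem~\ref{thm:main} only yields a dense subgraph. The next lemma lets us enlarge this subgraph until it is the whole graph.

\begin{lemma}\label{lem:irred}
Let $\pi\in\{\chi_\ell,\chiP,\chiDP,\AT\}$, let $G$ be $(\pi,q+1)$-critical, and let $f$ be the constant function $q$. For every proper subset $A$ of $V(G)$, including the empty set, the pair $(G-A,f_{-A})$ is not good.
\end{lemma}

\begin{proof}
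Suppose this pair is good. We know that $\pi(G[A])\le q$, and we show that $\pi(G)\le q$. For $\chiDP$ and $\AT$ this is Observation~\ref{obs:split}. For $\chi_\ell$, color $G[A]$ first, and then color $G-A$ from what remains of the lists.

For $\chiP$, the graph $G-A$ is $f_{-A}$-paintable, since Schauz \cite{Schauz} proved that an $f$-AT graph is $f$-paintable. In each round Painter first follows a winning strategy on $G[A]$. On $G-A$, Painter ignores the presented vertices that have a neighbor in $A$ colored in this round, and answers the rest by a winning strategy for $(G-A,f_{-A})$. A vertex $v$ is ignored at most $|N_G(v)\cap A|$ times, so Painter wins.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Let $q=k-1$, and let $f$ be the constant function $q$. If $q<500^2$, then the bound follows from the fact that $G$ has minimum degree at least $q$. If $\chi(G)=k$, then $G$ is $(\chi,k)$-critical, and the bound follows from \eqref{eq:KY}. So assume that $q\ge500^2$ and $\chi(G)\le q$.

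Let $A$ be a maximal subset of $V(G)$ with $c_{G,f}(A)\ge0$. Such a set exists because $c_{G,f}(\emptyset)=0$. Suppose $A\ne V(G)$. By Lemma~\ref{lem:irred} and Theorem~\ref{thm:main}, some nonempty $B\subseteq V(G)\setminus A$ has $c_{G-A,f_{-A}}(B)\ge50\sqrt q$. Then $c_{G,f}(A\cup B)>0$ by \eqref{eq:add}, contrary to the choice of $A$. Hence $A=V(G)$, which means that
\[
2|E(G)|\ge\Bigl(k-\frac{500}{\sqrt{k-1}}\Bigr)n. \qedhere
\]
\end{proof}

The main term of Theorem~\ref{thm:crit} cannot be improved, as the following well-known instance of the Haj\'os construction shows. Let $m\ge2$. Take vertices $y_0,\dots,y_m$ and disjoint cliques $T_1,\dots,T_m$, each on $k-2$ new vertices. Join $T_i$ completely to $y_{i-1}$ and $y_i$, and add the edge $y_0y_m$. This graph attains equality in \eqref{eq:KY}. It is not $(k-1)$-colorable, since all the vertices $y_i$ would need the same color. A subgraph of minimum degree at least $k-1$ must be the whole graph, so every proper subgraph is $(k-2)$-degenerate. Hence the graph is $(\pi,k)$-critical for each of the four parameters, and $a_\pi(k)\le k-\frac2{k-1}$.

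For DP-coloring there are slightly sparser examples. They combine the same cliques with the multiple cycles of Bernshteyn, Kostochka and Pron \cite{BKP}.

\begin{proposition}\label{prop:DP}
For every odd $k\ge5$ and every $m\ge3$, there is a $(\chiDP,k)$-critical graph $G$ with $n=m\bigl(1+\tfrac12(k-1)(k-3)\bigr)$ vertices and
\[
2|E(G)|=\Bigl(k-\frac2{k-1}\Bigr)n-\frac{k-3}{k-1}\,m .
\]
\end{proposition}

\begin{proof}
Let $q=k-1$. A \emph{link} from $u$ to $v$ is a clique on $q$ new vertices, of which $q-1$ are joined to $u$ and the remaining one is joined to $v$. Obtain $G$ from the cycle $C_m$ by adding $q/2-1$ links between the ends of each edge. A direct count gives the stated numbers of vertices and edges.

Consider a cover with lists of size $q$ and a link from $u$ to $v$. Let $z$ and $z'$ be vertices of the link adjacent to $u$ and $v$, respectively. Suppose a coloring of $u$ and $v$ does not extend to the link. Then $z$ and $z'$ each lose one color, and their remaining colors are perfectly matched, as otherwise a color could be saved and the link colored greedily. So the pairs of colors that do not extend form a matching between $L(u)$ and $L(v)$. Every perfect matching arises in this way: put it on the edge $z'v$, and use identity matchings on the other edges of the link. Thus each link acts as one more edge between $u$ and $v$, and $G$ acts as the $q$-regular multigraph obtained from $C_m$ by giving each edge multiplicity $q/2$.

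This multigraph is not DP-$q$-colorable. To see this, take an uncolorable cover of $C_m$ with lists of size $2$, replace each color by $q/2$ copies, and decompose the conflicts along each edge into $q/2$ perfect matchings.

If an edge inside or incident with a link is removed, then that link can always be colored last. So removing any edge of $G$ removes an edge of the multigraph, which can then be colored greedily. Hence $G$ is $(\chiDP,k)$-critical.
\end{proof}

\end{document}
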